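# Stable finiteness, the Haagerup property, and matrix approximation of crossed products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a stably finite separable nuclear C\*-algebra is quasidiagonal if all of its quotients satisfy the UCT. We also prove that stable finiteness and the MF property are equivalent for reduced crossed products of arbitrary type I algebras by amenable groups, free groups and graphs of amenable groups. The main tool is a lifting theorem for non-nuclear crossed products. It also shows that the reduced C\*-algebra of every hyperlinear group with the Haagerup property is MF.

## 1. Introduction

A separable C\*-algebra is *MF* if it embeds in $\prod M_{k_n}/\bigoplus M_{k_n}$. For nuclear algebras this is equivalent to quasidiagonality. MF algebras are stably finite, where a nonunital algebra is called stably finite if its unitization is. Blackadar and Kirchberg [BK] asked about the converse. It fails for general reduced crossed products, since there are non-MF groups (Eckhardt; see arXiv:2610.09524, §A.2). The known positive results are of two kinds.

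**Dynamics.** Stable finiteness implies MF for $C(X)\rtimes\mathbb Z$ (Pimsner [P1]), for crossed products of AF algebras by $\mathbb Z$ (Brown [Br]), and for those by free groups (Rainone [Ra], following Kerr–Nowak [KN]). Rainone and Schafhauser [RS] extended this to further coefficient algebras, including AH algebras of real rank zero.

Nuclear UCT algebras with a *faithful trace* are quasidiagonal by Tikuisis–White–Winter [TWW], and AF-embeddable by Schafhauser [S2]. Spielberg [Sp] treated type I algebras all of whose quotients are stably finite. The November 2026 survey [S4] records as open whether every stably finite type I algebra is quasidiagonal.

**Groups.** The algebra $C_r^*(\Gamma)$ is MF for free groups (Haagerup–Thorbjørnsen [HT]), amenable groups [TWW], amenable-by-free groups [RS], and amalgams of amenable groups over a normal subgroup [S3]. It is also MF for virtually special groups [MT] and for various doubles, graph products and extensions [G+, GKM].

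We use two classes of countable groups.

- $\mathcal T$ consists of the fundamental groups of finite graphs of amenable groups. It contains all amenable groups and all free groups of finite rank. These groups are exact [BO, Chapter 5].
- $\mathcal P$ consists of the groups with a series $1=\Gamma_0\le\dots\le\Gamma_n=\Gamma$ of normal subgroups such that each $\Gamma_i/\Gamma_{i-1}$ has the Haagerup property and, for $i\ge2$, is exact. It contains every group with the Haagerup property.

**Theorem A.** *Let $\Gamma\in\mathcal T$ act on a separable nuclear C\*-algebra $C$. Suppose that $(C/I)\rtimes H$ satisfies the UCT for every $\Gamma$-invariant ideal $I$ and every finite subgroup $H\le\Gamma$. Then $C\rtimes_r\Gamma$ is MF if and only if it is stably finite.*

The hypothesis holds whenever $C$ is type I. If $\Gamma$ is torsion-free, it holds whenever $C$ is an inductive limit of type I algebras. In particular:

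1. A stably finite separable nuclear algebra whose quotients all satisfy the UCT is quasidiagonal. This settles the type I problem. It also shows that a positive answer to the UCT problem would settle the Blackadar–Kirchberg problem for all nuclear algebras.
2. For every action of a countable amenable group on a compact metrizable space, $C(X)\rtimes\Gamma$ is quasidiagonal if and only if it is stably finite.
3. Rainone's equivalence of stable finiteness and MF holds for free group actions on all separable commutative algebras and all ASH algebras.

A tracial state is *hyperlinear* if it is pulled back along a unital \*-homomorphism into a tracial ultraproduct of matrix algebras. It is *MF* if the same holds for a norm ultraproduct. An algebra with a faithful MF trace is MF.

**Theorem B.** *Let $\Gamma\in\mathcal P\cup\mathcal T$ act on a separable unital nuclear C\*-algebra $C$, with $C\rtimes H$ satisfying the UCT for all finite $H\le\Gamma$. Then every faithful hyperlinear trace on $C\rtimes_r\Gamma$ is MF.*

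*In particular, such a group $\Gamma$ is hyperlinear if and only if there are maps $v_n:\Gamma\to U(k_n)$ with*
$$\|v_n(gh)-v_n(g)v_n(h)\|\to0,\qquad \operatorname{tr}v_n(g)\to\delta_{g,e},\qquad \Big\|\sum a_gv_n(g)\Big\|\to\Big\|\sum a_g\lambda_g\Big\|$$
*for all $g,h\in\Gamma$ and $a\in\mathbb C[\Gamma]$.*

Thus $C_r^*(\Gamma)$ is MF for the following groups:

- all lattices in $SO(n,1)$ and $SU(n,1)$;
- all countable subgroups of $GL_2$ over a field, such as $SL_2(\mathbb Z[1/p])$, which have the Haagerup property by [GHW];
- all (finitely generated free)-by-free groups;
- all pure braid groups, and hence all braid groups by induction from finite index;
- all groups in $\mathcal T$, including Baumslag–Solitar groups and arbitrary amalgams of two amenable groups.

The first four families are hyperlinear because they are locally residually finite, and the last by Lemma 2.2. For free groups we obtain a proof of the Haagerup–Thorbjørnsen MF theorem that uses no random matrices.

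We do not claim AF-embeddability in Theorem A, or that the $v_n$ in Theorem B are homomorphisms.

**Method.** As in Schafhauser's proof of the quasidiagonality theorem [S1], we lift a tracial approximation through an extension. By the UCT, the extension splits after adding a representation. That representation need not be nuclear, so the usual absorption theorems do not apply. We deform it into a weakly nuclear one while keeping a prescribed compact part almost fixed (§§3–4). For Theorem A we fix a tolerance and consider the smallest ideal that approximations of this tolerance can reach. This ideal turns out to be compact, so it carries a trace, and lifting that trace reaches a smaller ideal (§6).

## 2. Preliminaries

Tensor products are minimal and Hilbert modules are countably generated. Representations on Hilbert modules may be degenerate. We write $\mathbb K$ for the compact operators on $\ell^2$, $\mathcal Q$ for the universal UHF algebra, and $D^+$ for the forced unitization. We write $\lambda^\infty$ for the infinite multiple of the regular representation. Fix a free ultrafilter $\omega$.

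A separable algebra is MF if and only if it embeds in the norm ultrapower $\mathbb K_\omega$. Separable subalgebras of products and ultraproducts of MF algebras are MF. Cones are MF [Vo].

A representation $\nu:D\to\mathcal L(\mathcal E)$ on a Hilbert $I$-module is *weakly nuclear* if all the maps $d\mapsto(\langle\xi_i,\nu(d)\xi_j\rangle)_{i,j}\in M_n(I)$ are nuclear. Using an approximate unit, one sees that this passes to the unital extension of $\nu$ to $D^+$.

We use the following known results.

**(F1)** (Glimm's lemma; [BO, §1.7].) Let $D\subset B(H)$ be separable and unital, and contain no nonzero compact operator. Every u.c.p. map $D\to M_N$ is a point-norm limit of maps $W^*(\cdot)W$ with $W:\mathbb C^N\to H$ isometric.

**(F2)** ([BO, Appendix B].) Let $t$ be a unital self-adjoint map from an operator system in $D$ to $M_N$. Then $t$ is within $2(\|t\|_{cb}-1)$ of the restriction of a u.c.p. map on $D$.

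**(F3)** (Kasparov's isomorphism $\mathrm{Ext}^{-1}=KK^1$; [Bl, §§15, 17, 18].) Let $0\to N\to E\to Y\to0$ be a separable semisplit extension, with quotient map $x\mapsto\dot x$. Let $j:N\to I$ be a \*-homomorphism into a separable algebra, and let $\mu$ be the action of $E$ on $\mathcal G=N\otimes_jI$. If $j_*[E]=0$ in $KK^1(Y,I)$, there are a Hilbert $I$-module $\mathcal E$ and representations $\sigma:Y\to\mathcal L(\mathcal E)$ and $\sigma':Y\to\mathcal L(\mathcal G\oplus\mathcal E)$ with
$$\sigma'(\dot x)-\mu(x)\oplus\sigma(\dot x)\in\mathcal K(\mathcal G\oplus\mathcal E)\qquad(x\in E).$$

**(F4)** ([Bl, §23], [Sk].) A separable algebra $A$ satisfies the UCT if and only if it is $KK$-equivalent to a commutative algebra. Equivalently, $KK(A,D)=0$ whenever $D$ is separable with $K_*(D)=0$. In that case, an element of $KK(A,A)$ inducing the identity on $K_*(A)$ is invertible. Moreover $KK(A,I)=KK_{\rm nuc}(A,I)$, so every class is represented by two weakly nuclear representations that agree modulo compact operators.

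**Lemma 2.1.** *Let $\Gamma\in\mathcal P\cup\mathcal T$ act on a separable algebra $C$. If $C\rtimes H$ satisfies the UCT for all finite $H\le\Gamma$, then so does $C\rtimes_r\Gamma$.*

*Proof.* For groups with the Haagerup property this is [HK] together with [MN, §§8–9].

For $\Gamma\in\mathcal P$, induct on $n$. By Packer–Raeburn stabilization, $C\rtimes_r\Gamma$ is stably isomorphic to a reduced crossed product of $(C\rtimes_r\Gamma_{n-1})\otimes\mathbb K$ by $\Gamma/\Gamma_{n-1}$. The crossed product by a finite subgroup is stably isomorphic to $C\rtimes_r\Gamma'$, where $\Gamma'$ is its preimage in $\Gamma$. The Haagerup property and exactness pass to finite-index overgroups. Hence $\Gamma'$ has the shorter series $\Gamma_0,\dots,\Gamma_{n-2},\Gamma'$, and the induction applies.

For $\Gamma\in\mathcal T$, the crossed products by the vertex and edge groups satisfy the UCT. Pimsner's exact sequence [P2] for $KK(C\rtimes_r\Gamma,D)$ and (F4) finish the proof. ∎

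**Lemma 2.2.** *Let $\Gamma\in\mathcal T$ act on an injective von Neumann algebra $\mathcal N$ with separable predual, preserving a faithful normal semifinite trace. Then every corner of finite trace in $\mathcal N\rtimes\Gamma$ is Connes embeddable.*

*Proof.* Call a semifinite algebra *good* if its corners of finite trace are embeddable. It suffices to check this along one sequence of finite-trace projections increasing to $1$. Injective algebras are good.

The algebra $\mathcal N\rtimes\Gamma$ is built from injective algebras by finitely many amalgamated free products and HNN extensions over injective subalgebras. An HNN extension of $P$ over $R$ is a corner of $M_2(P)*_{R\oplus R}M_2(R)$ [Ue]. So consider $P_1*_RP_2$, with $P_1,P_2$ good, $R$ injective, and the trace semifinite on $R$.

Choose finite-trace projections $p_k\uparrow1$ in $R$. The subalgebras $p_kP_1p_k*_{p_kRp_k}p_kP_2p_k$ are embeddable by [BDJ]. They increase and have weakly dense union. So the corner cut by each $p_l$ is the closure of an increasing union of embeddable algebras. ∎

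## 3. From the trivial to the regular representation

Fix a finite symmetric set $F\subset\Gamma$ containing $e$, and $0<\varepsilon<1$. A *pair* $(\rho,U)$ consists of a unitary representation on a separable Hilbert space $H_\rho$ and a finite-dimensional subspace $U\subset H_\rho$.

Write $(\rho,U)\to(\rho',U')$ if there are a finite-rank positive contraction $k$ on $H_\rho$ and an isometry $V:H_\rho\to H_{\rho'}$ such that $k|_U=\mathrm{id}$, $V(\operatorname{ran}k)\subset U'$, and
$$\|[\rho(g),k]\|\le\varepsilon,\qquad\|(\rho'(g)V-V\rho(g))k\|\le\varepsilon\qquad(g\in F).$$

**Definition 3.1.** The group $\Gamma$ is *temperable* if, for all $F$ and $\varepsilon$, a finite chain of arrows leads from the trivial pair $(1,\mathbb C)$ to some pair $(\lambda^\infty,U)$.

Fix an integer $R\ge1/\varepsilon$ and put $S=F^R$. For a pair $(\rho,U)$ put $\widehat U=\operatorname{span}\rho(S)U$.

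**Lemma 3.2.** *Let $(\rho,U)$ be a pair.*

*(a) If $V:H_\rho\to H_{\rho'}$ is an isometry with $\|\rho'(g)V-V\rho(g)\|\le\varepsilon$ for $g\in F$, then $(\rho,U)\to(\rho',V\widehat U)$.*

*(b) Suppose that the map $t:\lambda_g\mapsto P_{\widehat U}\rho(g)|_{\widehat U}$ on $\operatorname{span}\{\lambda_g:g\in F\}$ has $\|t\|_{cb}<1+\varepsilon^2/4$. Then $(\rho,U)\to(\lambda^\infty,U')$ for some $U'$.*

*Proof.* Let $P_i$ be the projection onto $\operatorname{span}\rho(F^i)U$, and put $k=R^{-1}\sum_{i=0}^{R-1}P_i$. For $g\in F$ we have $\rho(g)P_i\rho(g)^*\le P_{i+1}$, so $\rho(g)k\rho(g)^*-k\le1/R$. Applying this also to $g^{-1}$ gives $\|[\rho(g),k]\|\le1/R$. This proves (a).

For (b), (F2) and (F1) give an isometry $V:\widehat U\to\ell^2(\Gamma)^\infty$ with $\|V^*\lambda^\infty_gV-t(\lambda_g)\|\le\varepsilon^2/2$ for $g\in F$. If $\xi\in\operatorname{ran}k$ is a unit vector, then $\rho(g)\xi\in\widehat U$, and
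$$\|\lambda_g^\infty V\xi-V\rho(g)\xi\|^2=2-2\operatorname{Re}\langle\rho(g)\xi,V^*\lambda_g^\infty V\xi\rangle\le\varepsilon^2.$$
Extend $V$ to an isometry on $H_\rho$. ∎

**Proposition 3.3.** *Every group in $\mathcal T$ is temperable.*

*Proof.* We use the Julg–Valette deformation [JV]. Let $X$ be the vertex set of the Bass–Serre tree. Fix a root $o$ and let $v'$ denote the parent of a vertex $v\ne o$. For $0\le t<1$ define vectors in $\ell^2(X)$ by
$$\xi_t(o)=\delta_o,\qquad\xi_t(v)=t\,\xi_t(v')+\sqrt{1-t^2}\,\delta_v.$$
They have dense span, and $\langle\xi_t(v),\xi_t(w)\rangle=t^{d(v,w)}$. Thus $\rho_t(g)\xi_t(v)=\xi_t(gv)$ defines a unitary representation.

For $v$ outside the geodesic $[o,g^{-1}o]$ we have $(gv)'=gv'$, and hence $\rho_t(g)\delta_v=\delta_{gv}$. So $t\mapsto\rho_t(g)$ is norm continuous.

For $t$ near $1$, the vector $\delta_o$ is $\varepsilon$-invariant under $F$. Repeated use of Lemma 3.2(a) therefore gives a chain from $(1,\mathbb C)$ to a pair $(\rho_0,U)$. The stabilizers are amenable, so the permutation representation $\rho_0$ extends to $C_r^*(\Gamma)$. Now apply Lemma 3.2(b). ∎

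**Proposition 3.4.** *Let $\Lambda$ be a normal subgroup of $\Gamma$ with the Haagerup property. If $G=\Gamma/\Lambda$ is exact and temperable, then $\Gamma$ is temperable. Consequently every group in $\mathcal P$ is temperable.*

*Proof.* The last assertion follows by induction, since the trivial group is temperable and extensions of exact groups are exact. Put $\delta=\varepsilon^2/4$.

*Step 1: a kernel.* Write $\bar x$ for the image of $x$ in $G$. By exactness there are a finite set $T\subset\Gamma$, mapping injectively to $G$, and nonnegative unit vectors $\alpha_y\in\ell^2(G)$ supported in $y\bar T$, with $\sup_{y\in G,\,g\in F}\|\alpha_y-\alpha_{y\bar g}\|$ as small as we like. For $z\in\bar x\bar T$, let $x_z$ be the element of $xT$ lying over $z$. For a normalized positive definite function $f\in c_0(\Lambda)$, put
$$\kappa_0(x,y)=\sum_z\alpha_{\bar x}(z)\,\alpha_{\bar y}(z)\,f(x_z^{-1}y_z).$$
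When $\Lambda=\Gamma$ and $T=\{e\}$, this is just $f(x^{-1}y)$.

The kernel $\kappa_0$ is positive definite, equals $1$ on the diagonal, and is invariant under left translation by $\Lambda$. For $y=xg$, the arguments of $f$ lie in $T^{-1}gT\cap\Lambda$. Hence $\sup_x|\kappa_0(x,xg)|\to0$ as $g\to\infty$. Choosing first $\alpha$ and then $f$, we arrange that $|1-\kappa_0(x,xg)|\le\delta$ for all $x\in\Gamma$ and $g\in F$.

Put $\kappa=(1-\delta)\kappa_0+\delta1_{x=y}$. Write $\kappa(x,y)=\langle\xi(x),\xi(y)\rangle$, where $\xi:\Gamma\to H$ is equivariant for a unitary representation $\pi$ of $\Lambda$. Then:

- $\|\xi(x)-\xi(xg)\|\le\varepsilon$ for $g\in F$;
- the Gram matrix of the $\xi(x)$ is at least $\delta$ times the identity;
- for each $\eta>0$, the set $Z_\eta=\{g:\sup_x|\kappa(x,xg)|>\eta\}$ is finite.

*Step 2: the chain.* Let $\rho_j$ act by right translation on the functions $\zeta:\Gamma\to\ell^2\otimes H^{\otimes j}$ with
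$$\zeta(lx)=(1\otimes\pi(l)^{\otimes j})\zeta(x)\quad(l\in\Lambda),\qquad\sum_{\Lambda x}\|\zeta(x)\|^2<\infty.$$
Then $\rho_0\cong\lambda_G^\infty$. Since $G$ is temperable, there is a chain from $(1,\mathbb C)$ to some $(\rho_0,U_0)$.

The isometries $(V_j\zeta)(x)=\zeta(x)\otimes\xi(x)$ satisfy the hypothesis of Lemma 3.2(a). So the chain continues through the pairs $(\rho_j,U_j)$, where $U_{j+1}=V_j\widehat U_j$. We show that Lemma 3.2(b) applies to $(\rho_L,U_L)$ for large $L$.

*Step 3: decay.* Put $W_0(x)=\mathbb C$ and $W_{j+1}(x)=\sum_{s\in S}W_j(xs)\otimes\xi(xs)$. By induction, every $\zeta\in\widehat U_j$ satisfies $\zeta(x)\in\ell^2\otimes W_j(x)$.

The space $W_L(x)$ is spanned by at most $|S|^L$ vectors $\xi(x_1)\otimes\dots\otimes\xi(x_L)$, indexed by distinct tuples with $x_i\in xS^L$. Their Gram matrix is at least $\delta^L$. So the coefficients of a unit vector in $W_L(x)$ have $\ell^1$-norm at most $(|S|/\delta)^{L/2}$.

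If $g\notin S^LZ_\eta S^L$, the inner product of a spanning vector of $W_L(x)$ with one of $W_L(xg)$ has modulus at most $\eta^L$. Let $P$ be the projection onto $\widehat U_L$. Cauchy–Schwarz over $\Lambda\backslash\Gamma$ gives
$$\|P\rho_L(g)P\|\le(\eta|S|/\delta)^L\qquad(g\notin S^LZ_\eta S^L).\tag{3.1}$$

*Step 4: the cb-norm.* We use a power trick as in [CHH]. Fix $m$ with $|S|^{1/m}<1+\varepsilon^2/4$, and put $\eta=\delta|S|^{-1}|F|^{-2m}$.

Let $a=\sum_{g\in F}a_g\otimes g$, with $a_g\in M_r$ and $\|\lambda(a)\|\le1$. Then $(a^*a)^{mL}$ is supported in $F^{2mL}$, and its coefficients are contractions. For a unit vector $v\in\mathbb C^r\otimes\widehat U_L$, Jensen's inequality and (3.1) give
$$\|\rho_L(a)v\|^{2mL}\le\langle v,\rho_L((a^*a)^{mL})v\rangle\le\sum_{g\in F^{2mL}}\|P\rho_L(g)P\|\le|Z_\eta|\,|S|^{2L}+1.$$
This bound does not depend on $r$. Its $2mL$-th root tends to $|S|^{1/m}$ as $L\to\infty$. Hence $\|t\|_{cb}<1+\varepsilon^2/4$ for large $L$. ∎

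## 4. Absorbing arbitrary representations

In this section $Y=C\rtimes_r\Gamma$, where $C$ is separable and nuclear, possibly nonunital, and $\Gamma$ is temperable.

**Lemma 4.1.** *Let $\sigma:Y\to\mathcal L(\mathcal E)$ be a representation on a Hilbert module. Let $X\subset Y$ and $\Xi\subset\mathcal E$ be finite, and let $\gamma>0$. There are a separable Hilbert space $H$, a unit vector $\Omega\in H$, a weakly nuclear representation $\nu:Y\to\mathcal L(\mathcal E\otimes H)$, and a c.p.c. map $\tilde\sigma:Y\to\mathcal L(\mathcal E\otimes H)$ such that:*

1. *$\tilde\sigma(y)-\nu(y)$ is compact for all $y\in Y$;*
2. *$\|\tilde\sigma(xy)-\tilde\sigma(x)\tilde\sigma(y)\|<\gamma$ for $x,y\in X$;*
3. *$\|\tilde\sigma(x)(\xi\otimes\Omega)-\sigma(x)\xi\otimes\Omega\|<\gamma$ for $x\in X$ and $\xi\in\Xi$.*

*Proof.* By linearity and density, we may assume that $X$ consists of contractions $cu_g$ with $g$ in a finite symmetric set $F\ni e$. Take a chain for $(F,\varepsilon)$, with $\varepsilon$ small. Use its isometries to regard all its spaces as subspaces of the last one, $H$, and extend each representation trivially on the complement.

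We obtain representations $\rho_0=1,\dots,\rho_L=\lambda^\infty$ on $H$ and finite-rank positive contractions $k_0,\dots,k_{L-1}$. Here $k_0$ is the projection onto a unit vector $\Omega$, and
$$k_{j+1}k_j=k_j,\qquad\|\rho_i(g)k_j-k_j\rho_{i'}(g)\|\le3\varepsilon\quad(g\in F,\ i,i'\in\{j,j+1\}).$$

By Fell absorption, $\sigma_j(cu_g)=\sigma(cu_g)\otimes\rho_j(g)$ defines a representation of the reduced crossed product $Y$. Put $\nu=\sigma_L$. For finite $T\subset\Gamma$, the compression of $\nu$ to $\mathcal E\otimes\ell^2(T)^\infty$ factors by c.p. maps through the nuclear algebra
$$\{(y_{st})\in M_T(Y):y_{st}\in Cu_{st^{-1}}\}\cong M_T(C).$$
Thus $\nu$ is weakly nuclear.

We glue the $\sigma_j$ by Voiculescu's method [Vo]. From a quasicentral approximate unit of $\mathcal K(\mathcal E)$, choose positive contractions $c_0,\dots,c_{L-1}$ with $c_{j+1}c_j=c_j$ and $\|[c_j,\sigma(x)]\|\le\varepsilon$ for $x\in X$. We also require $\|c_0\xi-\xi\|\le\varepsilon$ for $\xi\in\Xi\cup\sigma(X)\Xi$. Put
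$$e_j=c_j\otimes k_j,\quad e_{-1}=0,\quad e_L=1,\quad f_j=(e_j-e_{j-1})^{1/2},\quad\tilde\sigma=\sum_{j=0}^Lf_j\sigma_j(\cdot)f_j.$$
The operators $f_0,\dots,f_{L-1}$ and $1-f_L$ are compact, which gives (1).

The column $W=(f_j)_j$ is an isometry. The projection $WW^*=(f_if_j)_{i,j}$ is tridiagonal, with $f_j^2=e_j-e_{j-1}$ and $f_jf_{j+1}=(e_j-e_j^2)^{1/2}$. For $x\in X$ and $i,i'\in\{j,j+1\}$ we have
$$\|\sigma_i(x)e_j-e_j\sigma_{i'}(x)\|\le4\varepsilon.$$
Approximate $(s-s^2)^{1/2}$ on $[0,1]$ by polynomials without constant term. This gives the same estimate for $f_jf_{j+1}$ in place of $e_j$, with a bound $\varepsilon'$ that depends only on $\varepsilon$ and tends to $0$ with it. Estimating the three diagonals separately,
$$\big\|\big[WW^*,\textstyle\bigoplus_j\sigma_j(x)\big]\big\|\le8\varepsilon+2\varepsilon',$$
independently of $L$. This gives (2).

Finally, $W(\xi\otimes\Omega)$ is close to $(\xi\otimes\Omega,0,\dots,0)$ for $\xi\in\Xi\cup\sigma(X)\Xi$. This gives (3). ∎

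### The ideal of small rank

Fix integers $d_n\to\infty$. Let $J\subset\mathbb K_\omega$ consist of the elements represented by sequences with $\lim_\omega\operatorname{rank}(x_n)/d_n=0$. By a diagonal argument, every countable subset of $J$ lies in $e\mathbb K_\omega e$ for a single projection $e\in J$. In particular $J$ is a closed ideal. Let $q:\mathbb K_\omega\to\mathbb K_\omega/J$ be the quotient map.

We use *saturation*: a countable system of norm conditions on \*-polynomials in bounded unknowns has a solution in $\mathbb K_\omega$ if every finite part has approximate solutions. Membership in $J$ may be included among the conditions, because one projection $e\in J$ serves for a whole sequence of approximate solutions. Applied to a quasicentral approximate unit, saturation gives Kirchberg's σ-ideal property:

**(σ)** For every separable C\*-algebra $E\subset\mathbb K_\omega$ there is a positive contraction $h\in J$ that commutes with $E$ and acts as a unit on $E\cap J$.

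Now let $E\subset\mathbb K_\omega$ be separable. Put $I=E\cap J$, $D=q(E)$ and $\dot x=q(x)$. Let $\mu$ be the action of $E$ on the Hilbert module $I$ by left multiplication. For a representation $\nu$ of $D$ on a Hilbert $I$-module $\mathcal E$, put
$$T_\nu=\{(\dot x,\ \mu(x)\oplus\nu(\dot x)+k):x\in E,\ k\in\mathcal K(I\oplus\mathcal E)\}\subset D\oplus\mathcal L(I\oplus\mathcal E).$$
This is an extension of $D$ by $\mathcal K(I\oplus\mathcal E)$.

**Theorem 4.2.**

*(a) If $\nu$ is weakly nuclear, there is an injective \*-homomorphism $r:T_\nu\to\mathbb K_\omega$ of the form*
$$r(\dot x,\mu(x)\oplus\nu(\dot x)+k)=x+\iota(k),$$
*where $\iota:\mathcal K(I\oplus\mathcal E)\to J$ is an embedding that is the identity on the corner $I$.*

*(b) Let $p:D\to Y$ be a \*-homomorphism and let $\sigma:Y\to\mathcal L(\mathcal E)$ be any representation. There is an injective \*-homomorphism $r:T_{\sigma p}\to\mathbb K_\omega$ with $q(r(d,t))=d$.*

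Part (a) is a form of nuclear absorption (compare [S1]), which we prove directly. Part (b) removes the nuclearity assumption.

*Proof of (a).* Choose a projection $e=(e_n)\in J$ with $I\subset e\mathbb K_\omega e$ and $r_n=\operatorname{rank}e_n=o(d_n)$ along $\omega$.

*Claim.* Let $\theta:D^+\to M_N$ be u.c.p., let $X\subset E^+$ be finite, and let $\varepsilon>0$. There are $w_1,\dots,w_N\in\mathbb K_\omega$ with $\|(w_i^*xw_j)_{i,j}-\theta(\dot x)\otimes e\|\le\varepsilon$ for $x\in X$.

Assume $1\in X=X^*$, and fix representing sequences $(x_n)$ compatible with the unit and adjoints. Call a family of isometries $W_a:\mathbb C^N\to\ell^2$ *good at $n$* if, for all $x\in X$,
$$\|W_a^*x_nW_a-\theta(\dot x)\|<\varepsilon,\qquad W_a^*x_nW_b=0\quad(a\ne b).$$
For each $n$ choose a good family of the largest possible size $m_n\le r_n$. Let $f_n$ be the projection onto the span of the ranges of the operators $x_nW_a$. Then $f=(f_n)\in J$.

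Apply (σ) to $C^*(E,f)$, obtaining $h$. Let $\mathfrak h$ be the Hilbert space ultrapower of $\ell^2$. The subspace $\mathfrak h_0=\overline{(1-h)\mathfrak h}$ is $E^+$-invariant and is annihilated by $I$ and by $f$. So it carries a unital representation of $D^+$.

Finite-rank operators on $\mathfrak h$ are represented by sequences of bounded rank, so all compact operators on $\mathfrak h$ belong to $J$. If $x\in E^+\setminus I$, then $x(1-h)\notin J$. Hence no nonzero element of $D^+$ acts compactly on $\mathfrak h_0$.

By (F1) there is an isometry $W:\mathbb C^N\to\mathfrak h_0$ with $\|W^*xW-\theta(\dot x)\|<\varepsilon$ for $x\in X$. Since $fW=0$, we can represent $W$ by isometries whose ranges are orthogonal to $f_n$. For $\omega$-almost all $n$, these enlarge the chosen good family. By maximality, $m_n=r_n$ for $\omega$-almost all $n$.

Let $w_{i,n}$ vanish on $\ker e_n$ and send the $a$-th vector of an orthonormal basis of $\operatorname{ran}e_n$ to $W_a\delta_i$. The matrix $(w_{i,n}^*x_nw_{j,n})_{i,j}$ is then $\bigoplus_aW_a^*x_nW_a$. This proves the claim.

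Now let $\xi_1,\dots,\xi_l\in\mathcal E$. The map $d\mapsto(\langle\xi_i,\nu(d)\xi_j\rangle)$ on $D^+$ approximately factors through matrix algebras. Taking the square root of the Choi matrix of the second factor, we see that it is a point-norm limit of maps $b^*\theta(\cdot)b$, with $\theta:D^+\to M_N$ u.c.p. and $b\in M_{N\times l}(I)$. By the claim, the elements $v_j=\sum_iw_ib_{ij}$ approximately satisfy $v_i^*xv_j=\langle\xi_i,\nu(\dot x)\xi_j\rangle$ on any given finite subset of $E^+$.

Apply saturation along a dense sequence in $\mathcal E$ and extend by continuity. We get a map $V:\mathcal E\to\mathbb K_\omega$ with
$$V(\xi)^*xV(\eta)=\langle\xi,\nu(\dot x)\eta\rangle\qquad(x\in E^+).$$
Expanding squares shows that $V$ is an isometric $I$-module map into $J$ and that $xV(\xi)=V(\nu(\dot x)\xi)$. In particular $IV(\mathcal E)=0$.

So $\tilde V(b,\xi)=b+V(\xi)$ preserves inner products on $I\oplus\mathcal E$ and intertwines $\mu(x)\oplus\nu(\dot x)$ with left multiplication by $x$. Define $\iota$ on rank-one operators by $\iota(\alpha\langle\beta,\cdot\rangle)=\tilde V(\alpha)\tilde V(\beta)^*$. It is an embedding and is the identity on $I$. The formula for $r$ is therefore well defined and multiplicative. The map $r$ is injective on the ideal and induces the identity on the quotient $D$, so it is injective.

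*Proof of (b).* Take $\tilde\sigma$ and $\nu$ from Lemma 4.1. Regard $I\oplus\mathcal E$ as the summand $I\oplus(\mathcal E\otimes\Omega)$ of $I\oplus(\mathcal E\otimes H)$. By Lemma 4.1(1), the formula
$$\Phi(\dot x,\mu(x)\oplus\sigma(p\dot x)+k)=(\dot x,\mu(x)\oplus\tilde\sigma(p\dot x)+k)$$
defines a \*-linear map $T_{\sigma p}\to T_{\nu p}$. It has norm at most $3$ and is isometric on $\mathcal K(I\oplus\mathcal E)$. By Lemma 4.1(2) and (3), it can be made as multiplicative as we like on any finite set.

Compose these maps with the embeddings given by (a), and apply saturation on a countable dense \*-subalgebra over $\mathbb Q(i)$. We obtain a \*-homomorphism $r$ that is isometric on the ideal and satisfies $q(r(d,t))=d$. It is therefore injective. ∎

**Corollary 4.3.** *Let $D$ and $B_0$ be separable MF algebras, let $p:D\to Y$ be a \*-homomorphism, and let $\sigma$ be a representation of $Y$ on a Hilbert $B_0$-module $\mathcal E$. Then the algebra*
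$$\{(d,\sigma(pd)+k):d\in D,\ k\in\mathcal K(\mathcal E)\}$$
*is MF.*

*Proof.* Embed $B_0$ in $\prod_\omega M_{r_n}\subset\mathbb K_\omega$ and put $d_n=nr_n$, so that $B_0\subset J$. Amplify an embedding of $D$ with multiplicities $d_n$. This gives an embedding $\psi:D\to\mathbb K_\omega$ with $\psi(D)\cap J=0$.

Put $E=C^*(\psi(D),B_0)$ and $I=E\cap J$, and identify $q(E)$ with $D$. Using the module $\mathcal E\otimes_{B_0}I$, the map $(d,t)\mapsto(d,\mu(\psi(d))\oplus(t\otimes1))$ embeds our algebra in $T_{\sigma p\otimes1}$. Apply Theorem 4.2(b). ∎

## 5. The lifting theorem

Let $B=\prod_\omega M_{d_n}$ be the norm ultraproduct, and let $M$ be the corresponding tracial ultraproduct, which is a II$_1$ factor. Identify $\ell^2$ with $\mathbb C^{d_n}\otimes\ell^2$ in the $n$-th coordinate. Then $B\otimes\mathbb K\subset\mathbb K_\omega$. The intersection of the corner $B$ with $J$ is the trace-kernel ideal of $B$, so $q(B\otimes\mathbb K)=M\otimes\mathbb K$.

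**Theorem 5.1.** *Let $A=C\rtimes_r\Gamma$, with $C$ separable and nuclear and $\Gamma$ temperable, and suppose that $A$ satisfies the UCT. For every injective \*-homomorphism $\varphi:A\to M\otimes\mathbb K$ there is a \*-homomorphism $\psi:A\to\mathbb K_\omega$ with $q\psi=\varphi$. It can be chosen so that $K_0(\psi)$ vanishes on the kernel of $\varphi_*:K_0(A)\to K_0(M)=\mathbb R$.*

*Proof. Step 1: K-theory.* Put $\tilde B=q^{-1}(M\otimes\mathbb K)$ and $\tilde E=q^{-1}(\varphi(A))$. We have $K_1(M)=0$. Also $K_1(J)=0$, since $J$ is a directed union of ultraproducts of matrix algebras.

The group $K_0(B)$ consists of the integer sequences of size $O(d_n)$, modulo $\omega$. Its elements that are divisible by every integer form a rational vector space. This space maps onto $\mathbb R$: round $td_n$ to a multiple of $l_n!$, where $l_n\to\infty$ and $l_n!=o(d_n)$. Hence $K_0(\tilde B)\to\mathbb R$ has an additive section $s$.

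Compare the six-term sequences of $\tilde E$ and $\tilde B$. They show that $K_1(\tilde E)\cong K_1(A)$, and that
$$0\to K_0(J)\to K_0(\tilde E)\to K_0(A)\to0$$
is the pullback of the corresponding sequence for $\tilde B$. So there is a section $\Sigma:K_*(A)\to K_*(\tilde E)$ whose even part becomes $s\varphi_*$ in $K_0(\tilde B)$.

*Step 2: a lift.* Since $K_*(A)$ is countable, $\Sigma$ factors through $K_*(E)$ for a separable $E\subset\tilde E$ mapping onto $\varphi(A)$. Take $h$ from (σ). The c.p.c. map $x\mapsto(1-h)x$ on $E$ vanishes on $E\cap J$, so it descends to a lift of $\varphi$. After adjoining $h$ to $E$, we therefore have a semisplit extension
$$0\to I\to E\to A\to0,\qquad I=E\cap J.$$

By the UCT, the section $K_*(A)\to K_*(E)$ is induced by some $\alpha\in KK(A,E)$. The product $\alpha\cdot[q]\in KK(A,A)$ induces the identity, so it is invertible by (F4). Since $[q]\cdot[E]=0$, it follows that $[E]=0$ in $KK^1(A,I)$.

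Now (F3), with $j=\mathrm{id}$, provides $\sigma$ and $\sigma'$ such that $a\mapsto(\varphi(a),\sigma'(a))$ is a \*-homomorphism $A\to T_\sigma$. Composing with the map of Theorem 4.2(b) gives a lift $\psi_0$ of $\varphi$.

*Step 3: correcting $K_0$.* The difference $\Sigma-K_0(\psi_0)$ maps $K_0(A)$ into $K_0(J)$. Enlarge $E$ so that it contains $\psi_0(A)$ and this difference factors through $K_0(I)$. By the UCT and (F4), the resulting map $K_0(A)\to K_0(I)$ is induced by weakly nuclear representations $(\sigma_+,\sigma_-)$ that agree modulo compact operators.

Apply Theorem 4.2(a) with $\nu=\sigma_-$, and put
$$\psi(a)=r\big(\varphi(a),\mu(\psi_0(a))\oplus\sigma_+(a)\big).$$
This is a lift of $\varphi$, and the same formula with $\sigma_-$ gives $\psi_0$. Since $\iota$ is the identity on the full corner $I$, the difference $K_0(\psi)-K_0(\psi_0)$ is the map induced by $(\sigma_+,\sigma_-)$. Thus $\psi$ induces $s\varphi_*:K_0(A)\to K_0(\tilde B)$. ∎

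**Proof of Theorem B.** The algebra $A=C\rtimes_r\Gamma$ satisfies the UCT by Lemma 2.1, and $\Gamma$ is temperable by §3. A faithful hyperlinear trace $\tau$ gives a unital trace-preserving embedding $\varphi:A\to M$, where we may assume $d_n\to\infty$. Let $\psi$ be a lift from Theorem 5.1.

Each $\psi(a)$ differs from a representative of $\varphi(a)$ by operators of rank $o(d_n)$. Hence $\psi(1)$ is represented by projections of ranks $k_n$ with $\lim_\omega k_n/d_n=1$. So $\psi$ is a unital embedding into $\prod_\omega M_{k_n}$ that induces $\tau$.

For the statement about groups, take $C=\mathbb C$ and the canonical trace. Represent each $\psi(\lambda_g)$ by unitaries and pass to a subsequence. The converse is immediate. ∎

## 6. Stable finiteness

In this section a *trace* on a C\*-algebra $N$ is densely defined and lower semicontinuous, unless stated otherwise. Traces correspond to positive tracial functionals on the Pedersen ideal $\operatorname{Ped}(N)$. Each induces a homomorphism $\tau_*:K_0(N)\to\mathbb R$. Put $d_\tau(y)=\lim_n\tau(y^{1/n})$ for positive $y$.

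We use strict comparison in the following form ([Rø], [ERS, Proposition 6.2], and the Haagerup–Kirchberg theorem on quasitraces [BlK, Remark 2.29]).

**(F5)** Let $N$ be exact and $\mathcal Q$-stable, and let $y,z$ be positive matrices over $N$, with $y$ full. If $d_\tau(z)<1$ for every trace with $d_\tau(y)=1$, then $z\precsim y$.

Traces that are not densely defined play no role here, because they give the full element $y$ infinite dimension.

**Lemma 6.1.** *Let $A$ be unital, separable, exact, $\mathcal Q$-stable and stably finite. Let $N$ be a nonzero ideal generated by an element $b=(a-t)_+$, where $a\in N_+$ and $t>0$. Then $N$ has a nonzero trace $\tau$ such that $\tau_*$ vanishes on $G=\ker(K_0(N)\to K_0(A))$.*

*Proof.* Since $b$ is full and lies in $\operatorname{Ped}(N)$, the set $\Delta$ of traces with $\tau(b)=1$ is convex and compact for pointwise convergence on $\operatorname{Ped}(N)$. It may be empty. Every nonzero trace is a multiple of an element of $\Delta$.

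Each $x\in G$ is the index of a unitary matrix over $A/N$. Lift this unitary to a contraction $v$. The usual index formula reads
$$\tau_*(x)=\tau(f(v^*v))-\tau(f(vv^*))\tag{6.1}$$
for every continuous $f:[0,1]\to[0,1]$ that vanishes near $1$ and has $f(0)=1$. In particular $\tau\mapsto\tau_*(x)$ is continuous on $\Delta$.

Suppose that no element of $\Delta$ annihilates $G$. By compactness, none annihilates some finite subset of $G$. Separation in finite dimensions, followed by clearing denominators, gives $x\in G$ with $\tau_*(x)\ge1$ on $\Delta$. If $\Delta$ is empty, take $x=0$.

Choose $v$ for this $x$, and a positive contraction $c\in\operatorname{Ped}(N)$ with $cb=b$. Replace $v$ by $v\oplus(1-c)$. Then $f(v^*v)$ is full for every $f$ as above.

Choose $\beta$ such that, for all $\tau\in\Delta$, we have $d_\tau(b)\le\beta$ and $\tau(f(v^*v))\le\beta$ whenever $f$ is supported in $[0,\frac12]$. Fix an integer $m>3\beta+2$. Choose such functions $f_0,\dots,f_{m+1}$ with $f_{i+1}f_i=f_i$, and put
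$$y_i=f_i(v^*v),\qquad z_i=f_i(vv^*),$$
$$w=\bigoplus_{i=1}^mv(1-y_i),\qquad y=\bigoplus_{i=1}^my_{i-1},\qquad z=\bigoplus_{i=1}^mz_i.$$
Then $wy=0$. Also $ww^*+z$ is invertible, because $s(1-f_i(s))^2+f_i(s)>0$ on $[0,1]$.

For $\tau\in\Delta$, (6.1) gives $d_\tau(z_i)\le\tau(z_{i+1})\le\tau(y_{i+1})-1$. Summing over $i$,
$$d_\tau(z\oplus b)\le d_\tau(y)+3\beta-m<d_\tau(y).$$
By (F5), $z\oplus b\precsim y$. So for every $\eta>0$ there is a block column $R=\binom{R_1}{R_2}$ such that
$$RR^*=(z-\eta)_+\oplus(b-\eta)_+$$
and $R^*R$ lies in the hereditary subalgebra generated by $y$. In particular $wR^*=0$.

For small $\eta$, the element $(w+R_1)(w+R_1)^*=ww^*+(z-\eta)_+$ is invertible, and $R_2\ne0$. But $(w+R_1)R_2^*=0$. So the square matrix $w+R_1$ is right invertible and not invertible. This contradicts stable finiteness. ∎

**Proof of Theorem A.** Suppose that $A=C\rtimes_r\Gamma$ is stably finite.

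We may assume that $C$ is unital. Indeed, the UCT hypothesis passes to $C^+$, and $C^+\rtimes_r\Gamma$ is a split extension of $C_r^*(\Gamma)$ by $A$. An isometry in a matrix algebra over it has unitary image in the quotient. Multiplying by the adjoint of the lifted unitary gives an isometry over $A^+$, which must be unitary.

For an invariant ideal $I$, put $A_I=(C/I)\rtimes_r\Gamma$. Since $\Gamma$ is exact, $A$ is exact and $\ker(A\to A_I)=I\rtimes_r\Gamma$. For invariant ideals $I'\subset I$ and finite $H\le\Gamma$, the algebra $(I/I')\rtimes H$ is the kernel of a surjection of nuclear UCT algebras, so it satisfies the UCT. By Lemma 2.1, so does $(I/I')\rtimes_r\Gamma$.

*Step 1: reachable ideals.* Fix a finite self-adjoint set $X\subset A$ of contractions and $\varepsilon>0$. Call an invariant ideal $I$ *reachable* if there are a separable MF algebra $D$, a \*-homomorphism $p:D\to A_I$ and a c.p.c. map $\Psi:A\to D$ such that $p\Psi$ is the quotient map and
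$$\|\Psi(xy)-\Psi(x)\Psi(y)\|\le\varepsilon\qquad(x,y\in X).$$
If $I=0$, then $\Psi$ is isometric. So it suffices to show that $0$ is reachable for every $(X,\varepsilon)$.

The ideal $C$ is reachable, with $D=0$. A countable intersection $I$ of reachable ideals $I_k$ is reachable. To see this, take $\Psi=(\Psi_k)_k$ and $D=C^*(\Psi(A))\subset\prod D_k$, and note that $A_I\to\prod A_{I_k}$ is injective by faithfulness of the conditional expectations.

By separability there is therefore a smallest reachable ideal $I$, with data $(D,p,\Psi)$. Suppose $I\ne0$. Put $N=I\rtimes_r\Gamma$ and choose a strictly positive element $a\in I$.

*Step 2: $N$ is generated as an ideal by some $(a-1/k)_+$.* This is clear if $I=C$, so assume $I\ne C$. Let $I_k$ be the invariant ideal generated by $(a-1/k)_+$. We show that $I_k$ is reachable for large $k$, which forces $I_k=I$.

Exact algebras are locally reflexive, so $A\to A_I$ is locally split [BO, Chapter 9]. Let $s$ be a u.c.p. lift on the operator system spanned by $1$ and the images $\bar x$ of the elements $x\in X\cup X^2$. Given $\eta>0$, for large $k$ each $s(\bar x)-x$ is within $\eta$ of $I_k\rtimes_r\Gamma$.

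Let $\pi'$ be a faithful unital representation of $A_{I_k}$, viewed as a representation of $A$. Extend $\pi's$ to a u.c.p. map on $A_I$ and dilate it. We obtain a representation $\pi$ of $A$ that factors through $A_I$, and a projection $P$ with
$$\|P\pi(x)P-\pi'(x)\|\le\eta\qquad(x\in X\cup X^2).$$
It follows that $\|(1-P)\pi(x)P\|^2\le3\eta$ for $x\in X$. So on $X$, $\pi$ is within $\eta'=\eta+\sqrt{3\eta}$ of $\pi'\oplus\chi$, where $\chi$ is the compression of $\pi$ by $1-P$. As in [HR],
$$\pi^\infty\approx_{\eta'}\pi'^\infty\oplus\chi^\infty\cong\pi'^\infty\oplus\pi'^\infty\oplus\chi^\infty\approx_{\eta'}\pi'^\infty\oplus\pi^\infty.$$
Thus there are representations $\pi_0,\pi_1$ of $A$ on one Hilbert space, within $2\eta'$ of each other on $X$, such that $\pi_0$ factors through $A_I$ and $\pi_1$ induces a faithful representation of $A_{I_k}$.

Put $B_1=C^*(\pi_0(A),\pi_1(A))$. The mapping cylinder
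$$\{(d,f)\in D\oplus C([0,1],B_1):f(0)=\pi_0(pd)\}$$
is MF by Corollary 4.3, applied with $B_0=\mathcal E=C_0((0,1],B_1)$. Let $D'$ be its subalgebra defined by $f(1)\in\pi_1(A)\cong A_{I_k}$. Put
$$p'(d,f)=f(1),\qquad\Psi'(x)=\big(\Psi(x),\ t\mapsto(1-t)\pi_0(x)+t\pi_1(x)\big).$$
The multiplicative defect of the second coordinate is $t(1-t)(\pi_0(x)-\pi_1(x))(\pi_0(y)-\pi_1(y))$, which has norm at most $\eta'^2$. For small $\eta$, this shows that $I_k$ is reachable.

*Step 3: an invariant trace.* Put $Z=C_r^*(\Gamma*\mathbb F_2)\otimes\mathcal Q$. Since $\Gamma*\mathbb F_2\in\mathcal T$, the algebra $Z$ is exact, and it is MF by Lemma 2.2 and Theorem B. It has a unique tracial state $\tau_Z$ [PS]. By exactness of $A$, the algebra $A\otimes Z$ embeds in some $\prod M_{k_n}(A)/\bigoplus M_{k_n}(A)$, so it is stably finite.

By Step 2, Lemma 6.1 applies to the ideal $N\otimes Z$ of $A\otimes Z$. Let $\tilde\tau$ be the resulting trace. Pull it back to a trace $\tau$ on $N$ along the homomorphism
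$$A\to A\otimes Z,\qquad cu_g\mapsto cu_g\otimes\lambda_g.$$
The restriction $\tau|_I$ is $\Gamma$-invariant, and it is nonzero because $I\otimes1$ generates $N\otimes Z$ as an ideal. By naturality, $\tau_*$ vanishes on $\ker(K_0(N)\to K_0(A))$.

Uniqueness of $\tau_Z$ gives $\tilde\tau(y\otimes z)=\tilde\tau(y\otimes1)\tau_Z(z)$ for $y\in\operatorname{Ped}(N)$. Hence $\tau(cu_g)=0$ for $c\in\operatorname{Ped}(I)$ and $g\ne e$. Compressing by an approximate unit in $\operatorname{Ped}(I)$, we conclude that $\tau$ is $\tau|_I$ composed with the conditional expectation $N\to I$.

*Step 4: lifting the trace.* Let $I'\subsetneq I$ be the kernel of the GNS representation of $\tau|_I$, and let $\mathcal N$ be the injective von Neumann algebra it generates. Put $N'=(I/I')\rtimes_r\Gamma$. This algebra embeds in $\mathcal M=\mathcal N\rtimes\Gamma$, and the canonical trace of $\mathcal M$ induces $\tau$.

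The spectral projections $p_l=1_{(1/l,\infty)}(a)\in\mathcal N$ have finite trace, and $N'$ lies in the norm closure of $\bigcup_lp_l\mathcal Mp_l$. By Lemma 2.2 there are trace-preserving embeddings $p_l\mathcal Mp_l\to M\otimes\mathbb K$. After conjugating, we may assume that the image of $p_i$ does not depend on $l\ge i$. A diagonal argument in the tracial ultraproduct then gives a trace-preserving embedding $\varphi:N'\to M\otimes\mathbb K$.

Consider the extension
$$0\to N'\to A_{I'}\to A_I\to0\tag{6.2}$$
and its index map $\partial:K_1(A_I)\to K_0(N')$. By Step 3 and naturality, $\varphi_*\partial=0$. Theorem 5.1 therefore gives an embedding $\theta:N'\to D_1$ into a separable subalgebra $D_1\subset\mathbb K_\omega$, with $\theta_*\partial=0$.

*Step 5: $I'$ is reachable.* We use the vanishing of the index map to split the extension, as in [Sp, BD]. First we make (6.2) semisplit. Let $h\in(N')_\omega$ be given by a quasicentral approximate unit, and put
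$$E=C^*(A_{I'},h)\subset(A_{I'})_\omega,\qquad N''=E\cap(N')_\omega.$$
The extension $0\to N''\to E\to A_I\to0$ has the c.p.c. section induced by $x\mapsto(1-h)x$. Its index map is $\partial$ followed by the map induced by $N'\subset N''$.

The separable algebra $C^*(D_1,\theta_\omega(N''))\subset(D_1)_\omega$ is MF, so it embeds in $\mathcal Q_\omega$. The algebra $\mathcal Q_\omega$ has divisible $K_0$ and trivial $K_1$. Hence the image lies in a separable subalgebra $B_0\subset\mathcal Q_\omega$ with the same two properties. We obtain an embedding $j:N''\to B_0$ that kills the index map. The UCT gives
$$KK^1(A_I,B_0)=\operatorname{Hom}(K_1(A_I),K_0(B_0)),$$
so $j_*[E]=0$.

Take $\mu,\sigma,\sigma'$ from (F3), and form the pullback
$$D'=\{(d,x)\in D\oplus A_{I'}:p(d)\text{ is the image of }x\text{ in }A_I\}.$$
The map $(d,x)\mapsto(d,\mu(x)\oplus\sigma(pd))$ is injective, because $\mu$ is faithful on $N'$. Its image lies in $\{(d,\sigma'(pd)+k):d\in D,\ k\text{ compact}\}$, which is MF by Corollary 4.3. Thus $D'$ is MF.

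Let $\Psi':A\to D'$ have as its two coordinates $\Psi$ and the quotient map $A\to A_{I'}$. It has the same multiplicative defect as $\Psi$. Taking $p'$ to be the second coordinate projection shows that $I'$ is reachable. This contradicts the minimality of $I$.

Hence $0$ is reachable for every $(X,\varepsilon)$, and $A$ is MF. The converse holds for all C\*-algebras. ∎

## References

[Bl] B. Blackadar, *K-theory for operator algebras*, 2nd ed., Cambridge Univ. Press, 1998.

[BK] B. Blackadar, E. Kirchberg, Generalized inductive limits of finite-dimensional C\*-algebras, *Math. Ann.* 307 (1997).

[BlK] E. Blanchard, E. Kirchberg, Non-simple purely infinite C\*-algebras: the Hausdorff case, *J. Funct. Anal.* 207 (2004).

[Br] N. Brown, AF embeddability of crossed products of AF algebras by the integers, *J. Funct. Anal.* 160 (1998).

[BD] N. Brown, M. Dadarlat, Extensions of quasidiagonal C\*-algebras and K-theory, *Adv. Stud. Pure Math.* 38 (2004).

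[BDJ] N. Brown, K. Dykema, K. Jung, Free entropy dimension in amalgamated free products, *Proc. London Math. Soc.* 97 (2008).

[BO] N. Brown, N. Ozawa, *C\*-algebras and finite-dimensional approximations*, Amer. Math. Soc., 2008.

[CHH] M. Cowling, U. Haagerup, R. Howe, Almost $L^2$ matrix coefficients, *J. Reine Angew. Math.* 387 (1988).

[ERS] G. Elliott, L. Robert, L. Santiago, The cone of lower semicontinuous traces on a C\*-algebra, *Amer. J. Math.* 133 (2011).

[G+] D. Gao et al., A new source of purely finite matricial fields, arXiv:2603.24502.

[GKM] D. Gao, S. Kunnawalkam Elayavalli, M. Mj, Strongly converging unitary representations for extensions by exact groups, arXiv:2607.29571.

[GHW] E. Guentner, N. Higson, S. Weinberger, The Novikov conjecture for linear groups, *Publ. Math. IHÉS* 101 (2005).

[HR] U. Haagerup, M. Rørdam, Perturbations of the rotation C\*-algebras and of the Heisenberg commutation relation, *Duke Math. J.* 77 (1995).

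[HT] U. Haagerup, S. Thorbjørnsen, A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group, *Ann. of Math.* 162 (2005).

[HK] N. Higson, G. Kasparov, E-theory and KK-theory for groups which act properly and isometrically on Hilbert space, *Invent. Math.* 144 (2001).

[JV] P. Julg, A. Valette, K-theoretic amenability for $SL_2(\mathbb Q_p)$, and the action on the associated tree, *J. Funct. Anal.* 58 (1984).

[KN] D. Kerr, P. Nowak, Residually finite actions and crossed products, *Ergodic Theory Dynam. Systems* 32 (2012).

[MT] M. Magee, J. Thomas, Strongly convergent unitary representations of right-angled Artin groups, arXiv:2308.00863.

[MN] R. Meyer, R. Nest, The Baum–Connes conjecture via localisation of categories, *Topology* 45 (2006).

[PS] W. Paschke, N. Salinas, C\*-algebras associated with free products of groups, *Pacific J. Math.* 82 (1979).

[P1] M. Pimsner, Embedding some transformation group C\*-algebras into AF-algebras, *Ergodic Theory Dynam. Systems* 3 (1983).

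[P2] M. Pimsner, KK-groups of crossed products by groups acting on trees, *Invent. Math.* 86 (1986).

[Ra] T. Rainone, MF actions and K-theoretic dynamics, *J. Funct. Anal.* 267 (2014).

[RS] T. Rainone, C. Schafhauser, Crossed products of nuclear C\*-algebras and their traces, *Adv. Math.* 347 (2019).

[Rø] M. Rørdam, The stable and the real rank of $\mathcal Z$-absorbing C\*-algebras, *Internat. J. Math.* 15 (2004).

[S1] C. Schafhauser, A new proof of the Tikuisis–White–Winter theorem, *J. Reine Angew. Math.* 759 (2020).

[S2] C. Schafhauser, Subalgebras of simple AF-algebras, *Ann. of Math.* 192 (2020).

[S3] C. Schafhauser, Finite dimensional approximations of certain amalgamated free products of groups, *Groups Geom. Dyn.*

[S4] C. Schafhauser, On the AF embedding problem, arXiv:2611.27471.

[Sk] G. Skandalis, Une notion de nucléarité en K-théorie, *K-Theory* 1 (1988).

[Sp] J. Spielberg, Embedding C\*-algebra extensions into AF algebras, *J. Funct. Anal.* 81 (1988).

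[TWW] A. Tikuisis, S. White, W. Winter, Quasidiagonality of nuclear C\*-algebras, *Ann. of Math.* 185 (2017).

[Ue] Y. Ueda, Remarks on HNN extensions in operator algebras, *Illinois J. Math.* 52 (2008).

[Vo] D. Voiculescu, A note on quasi-diagonal C\*-algebras and homotopy, *Duke Math. J.* 62 (1991).
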